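\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\adeg}{\widehat{\deg}\,}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gr}{\mathrm{Gr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{On the Zilber--Pink conjecture for ball quotients\\ and Complex Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Using products of abelian varieties with Complex Multiplication to bound heights, we prove the Zilber--Pink conjecture for all Shimura varieties uniformized by a complex ball. The same argument settles the case of CM factors for Hodge generic subvarieties of $\mathcal A_g$. Our approach combines a product of CM types, as used by Yalkinoglu \cite{Yal}, with vector valued modular forms, and completes for these varieties the strategy of Habegger and Pila \cite{HP16} and of Daw and Ren \cite{DR}.
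\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\medskip\noindent 2020 Mathematics Subject Classification: 11G18, 11G15, 11G50, 14G35

\section{Introduction}

In \cite{Zil} and \cite{Pink} Zilber and Pink predicted that a subvariety of a Shimura variety has unexpected intersections with special subvarieties for only finitely many reasons. For special points this is the Andr\'e--Oort conjecture, now a theorem \cite{Tsi,PST}. One would like to have simple Shimura varieties of arbitrarily large dimension for which the whole prediction can be proved. We show that the ball quotients are such varieties.

\subsection*{Background}
Let $S$ be a connected Shimura variety over $\C$. For an irreducible closed subvariety $N\subset S$ let $\langle N\rangle$ be the smallest special subvariety containing it, and put
\[ \delta(N)=\dim\langle N\rangle-\dim N. \]
We call $N$ \textbf{Hodge generic} if $\langle N\rangle=S$. A subvariety $N$ of $V$ is \textbf{optimal} in $V$ if $\delta(N')>\delta(N)$ for all irreducible $N'$ with $N\subsetneq N'\subset V$. The \textbf{Zilber--Pink conjecture} asserts that every $V$ has only finitely many optimal subvarieties.

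We call $S$ a \textbf{ball quotient} if its symmetric domain is the unit ball of $\C^n$. Examples are the Picard modular varieties and the compact quotients attached to hermitian forms over CM fields or division algebras. For $n\le2$ the conjecture reduces to Andr\'e--Oort. For $n\geq 3$ it has been open, as far as we know, already for curves in threefolds.

The geometric part of the conjecture is known for all $S$ (see \cite{DR,MPT,BKU}). What is missing in general is a bound for the height of the isolated intersection points in terms of their degree. Habegger and Pila \cite{HP12} found one for asymmetric curves in products of modular curves. Daw and Orr \cite{DO21,DO23} found one, by means of G-functions, for curves in $\mathcal A_g$ with a totally multiplicative degeneration. No degeneration is available on a compact Shimura variety.

\subsection*{Statement of our result}
\begin{theorem}\label{main}
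Let $S$ be a ball quotient and $V\subset S$ an irreducible closed subvariety over $\C$. Then $V$ has only finitely many optimal subvarieties. In particular, if $V$ is Hodge generic, its intersection with the union of all special subvarieties of codimension greater than $\dim V$ is not Zariski dense in $V$.
\end{theorem}

Our method also applies to the moduli space $\mathcal A_g$ of principally polarized abelian varieties. Put $c(k)=\dim\mathcal A_g-\dim\mathcal A_{g-k}=k(2g-k+1)/2$.

\begin{theorem}\label{siegel}
Let $1\le k\le g$ and let $V\subset\mathcal A_g$ be Hodge generic with $\dim V<c(k)$. Then the points of $V$ whose abelian variety contains a CM abelian subvariety of dimension $k$ are not Zariski dense in $V$.
\end{theorem}

For $g=2$, $k=1$ this is the $E\times CM$ problem, solved in \cite{DO21} for curves that meet the $0$-dimensional boundary stratum. Since the Torelli locus is Hodge generic, we also see that for $g\ge4$ the curves whose Jacobian has a CM factor of dimension at least $4$ are not Zariski dense in $\mathcal M_g$.

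\subsection*{Idea of our construction}
In \cite{Yal}, following Shimura and Wei, the Serre group is mapped into a symplectic group by a product of CM types. Modular functions are then pulled back along this map, so that their values come under the control of Complex Multiplication. We use such a product in one step, at points $s$ which are not CM points. Two objects are involved in our proof.

\subsubsection*{I) The definite part}
If $s$ lies on a special subvariety of codimension $k$ of a ball quotient, then the space $\Omega_s$ of differentials of its abelian variety has a direct summand $U_s$ which does not move along that subvariety. In general $U_s$ does not come from a CM factor. But its determinant is governed by the Serre group, and can therefore be mapped to the differentials of a product of CM abelian varieties. This shows that $U_s$ has small Arakelov degree (Proposition \ref{small}).

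\subsubsection*{II) The modular forms}
If $\dim V\le k$, the Hodge bundle on $V$ is so positive that there are vector valued modular forms on $V$ with a nonzero projection to $U_s$. The product formula for the projected value bounds the height of $s$ by the degree of $U_s$ (Proposition \ref{ineq}).

The passage from a curvature form to a height inequality is modelled on Habegger's bounded height theorem \cite{Hab} and on \cite{DGH}. For curves the underlying positivity goes back to Fujita \cite{Fuj}. Expressing other heights through CM types is also a step in \cite{PST}. Once the height is bounded we follow \cite{HP16,DR}. The results we quote are stated in the two appendices.

\subsection*{Notations and conventions}
We fix $\Qb\subset\C$. Subvarieties are closed. For an abelian variety $A$ over $\Qb$ we write $h(A)$ for the maximum of $1$ and its stable Faltings height, and $\Omega_A\subset H^1(A,\C)$ for its invariant differentials.

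The space $\Omega_A$ is defined over $\Qb$ and carries the lattice coming from the semi-abelian model of $A$ over a large number field. A polarization provides the Hodge metric at every complex embedding. Subspaces and quotients defined over $\Qb$ get the induced lattices and metrics, and $\adeg$ denotes their Arakelov degree divided by the degree of the number field. For a principal polarization $\adeg\Omega_A$ is the Faltings height, up to a constant depending on $\dim A$.

The letter $C$ denotes positive constants which depend only on the fixed data and may change from line to line; $C_\varepsilon$ depends in addition on $\varepsilon>0$.

\section{On the case of a curve and $E=\Q(i)$}
We first look at an example, which is not needed for the proofs. Let $S$ parametrize abelian fourfolds with an action of $\Z[i]$ of signature $(3,1)$, so that $\dim S=3$, and let $V\subset S$ be a Hodge generic curve. We want $V$ to meet the special curves in finitely many points. Here are two kinds of special curves.

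On the first kind, $A_s$ is isogenous to $A'\times B^2$, where $B$ is the elliptic curve $y^2=x^3+x$. Then $\Omega_s$ has the quotient $\Omega_{B^2}$, whose degree is at most logarithmic in the degree of the isogeny. On the other hand the Hodge bundle is ample on $V$, so all quotients of $\Omega_s$ have degree at least $h(A_s)/C-C$. Hence $h(A_s)$ is small.

On the second kind, a quartic CM field $E'\supset\Q(i)$ acts on $A_s$, and there need not be any CM factor. Let $\sigma_1,\sigma_2$ be the embeddings of $E'$ fixing $i$. Their eigenspaces in $H^1$ are planes, which meet $\Omega_s$ in dimensions $2$ and $1$, say. Take CM abelian surfaces $B_1,B_2$ of types $\{\sigma_1,\sigma_2\}$ and $\{\sigma_1,\bar\sigma_2\}$. Then
\[ \textstyle\bigwedge^2_{E'}H^1(A_s,\Q)\cong H^1(B_1,\Q)\otimes_{E'}H^1(B_2,\Q) \]
as Hodge structures. So the determinant of the $\sigma_1$-eigenspace of $\Omega_s$ becomes a line in $\Omega_{B_1}\otimes\Omega_{B_2}$, and we can argue as before, provided that we control this isomorphism at all places.

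\section{Two Shimura data and a subspace}

\subsection{The common setting}\label{setting}
Let $X\subset\mathbb H_g$ be a connected component of a Shimura subdatum of the Siegel datum, whose group has $\Q$-simple adjoint group. Let $\pi:X\to S=\Gamma\backslash X$ be the quotient by a neat congruence subgroup $\Gamma$ lying in the level $3$ subgroup of $Sp_{2g}(\Z)$. Then $S$ carries a principally polarized abelian scheme $A$, and $S\to\mathcal A_g$ has finite fibres. We also fix a Rosati stable subalgebra $\mathcal D\subset\End(A/S)\otimes\Q$. All this is defined over a number field $K$, which we enlarge when convenient.

Over $X$ we identify $H^1(A_\tau,\Z)$ with $\Z^{2g}$ and put $H=\C^{2g}$. The map $\tau\mapsto\Omega_\tau\subset H$ embeds $X$ into the Lagrangian Grassmannian, and we write $\check X$ for its Zariski closure. For $\tau\in\check X$ and a subspace $U\subset\Omega_\tau$ put
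\[ \rho(\tau,U)=\operatorname{rank}\big(T_\tau\check X\to\Hom(U,H/\Omega_\tau)\big). \]
The condition $\rho\ge r$ is Zariski open on the variety of such pairs. The kernel of the displayed map contains the tangent space of
\[ Y_U=\{\tau'\in\check X\mid U\subset\Omega_{\tau'}\}, \]
so that
\begin{equation}\label{dimY}
\dim_\tau Y_U\le\dim S-\rho(\tau,U).
\end{equation}

\begin{definition}
For $s\in S$ let $\mathcal Z_s$ be the centre of the commutant of $\mathcal D$ in $\End(A_s)\otimes\Q$. The \textbf{definite part} $U_s$ is the sum of those eigenspaces of $\mathcal Z_s$ in $H^1(A_s,\C)$ which are contained in $\Omega_s$. We put $\rho(s)=\rho(\tau,U_s)$, where $\pi(\tau)=s$.
\end{definition}

The algebra $\mathcal Z_s$ is Rosati stable. Hence it is a product of totally real and CM fields, and its eigenspaces are orthogonal for the Hodge metric. The number $\rho(s)$ is the rank of a Kodaira--Spencer map, so on $S(\Qb)$ it is invariant under $Gal(\Qb/K)$.

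To a Hodge generic $V\subset S$ Proposition \ref{V0} attaches a proper closed subset $V_0\subset V$. Writing $d(s)=[K(s):K]$, we can state the result behind both of our theorems.

\begin{theorem}\label{general}
Let $V\subset S$ be Hodge generic, of positive dimension and defined over $K$.
\begin{itemize}
\item[(i)] If $s\in V(\Qb)\setminus V_0$ and $\rho(s)\ge\dim V$, then $h(A_s)\le C_\varepsilon\, d(s)^\varepsilon$ for all $\varepsilon>0$.
\item[(ii)] Only finitely many $s\in V(\Qb)\setminus V_0$ satisfy $\rho(s)>\dim V$.
\end{itemize}
\end{theorem}

\subsection{Datum I: the Siegel space}
Take $X=\mathbb H_g$ and $\mathcal D=\Q$.

\begin{lemma}\label{lemsiegel}
If $A_s$ contains a CM abelian subvariety of dimension $k$, then $\rho(s)\ge c(k)$.
\end{lemma}
\begin{proof}
On a CM isotypic component of $A_s$ every eigenspace of the centre has type $(1,0)$ or $(0,1)$. Hence $\dim U_s\ge k$. The tangent space of $\check X$ consists of all symmetric forms on $\Omega_s$, and the map defining $\rho(s)$ has as kernel the symmetric forms on $\Omega_s/U_s$. So $\rho(s)=c(\dim U_s)\ge c(k)$.
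\end{proof}

\subsection{Datum II: the ball}\label{ball}
By the classification of groups of type $A$ (see \cite[Ch.~2]{PR}), a ball quotient of dimension $n\ge2$ has a finite cover of the following PEL type. The algebra $\mathcal D$ is a division algebra of degree $e$ over a CM field $E$, with a positive involution of the second kind, and the group consists of the $\mathcal D$-linear symplectic similitudes of $\Q^{2g}$. For each embedding $\sigma$ of $E$ we have $H_\sigma=\C^e\otimes N_\sigma$, where $\mathcal D$ acts on the first factor and the group on the second, which is a hermitian space of dimension $n+1$. For one embedding $\sigma_0$ the space $N=N_{\sigma_0}$ has signature $(n,1)$, and for $\sigma\ne\sigma_0,\bar\sigma_0$ the space $N_\sigma$ is definite.

The ball $X$ is the set of positive definite hyperplanes $P\subset N$. For the corresponding point $\tau$ we have
\[ \Omega_\tau\cap H_{\sigma_0}=\C^e\otimes P,\qquad \overline\Omega_\tau\cap H_{\sigma_0}=\C^e\otimes P^\perp. \]

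\begin{lemma}\label{lemball}
For every $s\in S$ we have $\rho(s)\ge\operatorname{codim}\langle s\rangle$.
\end{lemma}
\begin{proof}
Let $\tau$ be a lift of $s$ and $M$ its Mumford--Tate group. Then $\langle s\rangle$ is the image of $X'=M(\R)^+\tau$, a totally geodesic complex submanifold of the ball. Therefore $X'=\{P\mid P\supset N_0\}$, where $N_0=\bigcap_{P\in X'}P$ is positive definite of dimension $k=\operatorname{codim}\langle s\rangle$. Its orthogonal complement $N_1$ is spanned by the lines $P^\perp$ with $P\in X'$. Let $p$ be the projector of $H$ onto $\C^e\otimes N_0$ along $\C^e\otimes N_1$ and the other $H_\sigma$.

The group $M(\R)^+$ preserves $X'$, hence $N_0$ and $N_1$. So $p$ commutes with $M$ and with $\mathcal D$. This means $p\in\mathcal E\otimes\C$, where $\mathcal E$ is the commutant of $\mathcal D$ in $\End(A_s)\otimes\Q$. Conversely, $\mathcal E\otimes\C$ preserves each $H_\sigma$ and the Hodge decomposition at every point of $X'$. So it preserves $\C^e\otimes N_0$ and $\C^e\otimes N_1$, and $p$ lies in its centre $\mathcal Z_s\otimes\C$.

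Thus $\C^e\otimes N_0$ is a sum of eigenspaces of $\mathcal Z_s$. It lies in $\Omega_s$, hence in $U_s$. Finally, the restriction map from $T_\tau X=\Hom(P,N/P)$ to $\Hom(N_0,N/P)$ has rank $k$.
\end{proof}

\section{About the degree of the definite part}

In this section $A$ is any principally polarized abelian variety of dimension $g$ over $\Qb$, and constants depend only on $g$. Let $\mathcal Z\subset\End(A)\otimes\Q$ be a commutative Rosati stable subalgebra. We say that $(A,\mathcal Z)$ has \textbf{size at most $T$}, where $T\ge2$, if $H^1(A,\Z)$ has a basis in which
\begin{itemize}
\item[a)] the Gram matrix of the Hodge metric and its inverse have entries of absolute value at most $T$, and
\item[b)] $\mathcal Z$ is generated by an integer matrix $\alpha$ with entries of absolute value at most $T$.
\end{itemize}

\begin{proposition}\label{small}
Suppose that $(A,\mathcal Z)$ has size at most $T$. Let $\sigma$ be a character of $\mathcal Z$ whose eigenspace $H_\sigma\neq0$ is contained in $\Omega_A$, and let $Q_\sigma$ be the quotient of $\Omega_A$ by its other eigenspaces. Then
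\[ \adeg Q_\sigma\le C_\varepsilon T^\varepsilon\qquad\text{for all }\varepsilon>0. \]
\end{proposition}

The proof takes up the rest of this section.

\subsection{The product of CM types}
Put $\lambda=\sigma(\alpha)$ and $E'=\Q(\lambda)$. Since $H_{\bar\sigma}\subset\overline\Omega_A$, the character $\sigma$ is not real, so $E'$ is a CM field. The conjugates of the algebraic integer $\lambda$ are bounded by $2gT$, whence $|\operatorname{disc}E'|\le T^C$.

Let $A'\subset A$ be the abelian subvariety on which $\mathcal Z$ acts through $E'$, and let $r=\dim_{E'}H^1(A',\Q)$. For an embedding $\sigma'$ of $E'$ put $a(\sigma')=\dim(H_{\sigma'}\cap\Omega_A)$. Then $a(\sigma')+a(\bar\sigma')=r$ and $a(\sigma)=r$.

The variety $A'$ has potentially good reduction everywhere. Indeed, the characters of the toric part of a semi-abelian reduction span an $E'$-vector space. If this space were nonzero, the Raynaud extension would show that every embedding of $E'$ occurs in $\Omega_{A'}$. But $\bar\sigma$ does not occur.

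The function $a$ is a cocharacter of $Res_{E'/\Q}\mathbb G_m$ satisfying the Serre condition. As in \cite[3.2]{Yal} we pass to a product of CM types. Treating each pair $\{\sigma',\bar\sigma'\}$ separately, we find CM types $\Phi_1,\dots,\Phi_r$ of $E'$ with
\begin{equation}\label{types}
a=1_{\Phi_1}+\dots+1_{\Phi_r}.
\end{equation}
All of them contain $\sigma$. Let $B_j$ be the CM abelian variety with $H^1(B_j,\Z)=\mathcal O_{E'}$ on whose differentials $E'$ acts through $\Phi_j$.

We polarize $B_j$ by a form $Tr(\xi_jx\bar y)$ on the inverse different, with $\xi_j=(\operatorname{disc}E')^2(\eta_j-\bar\eta_j)$. Here $\eta_j\in\Z[\lambda]$ is chosen so that the imaginary parts of its conjugates have the signs required by $\Phi_j$. The lattice $\Z[\lambda]$ has covering radius at most $T^C$, so we may assume that all conjugates of $\xi_j$ are at most $T^C$ in absolute value. As $\xi_j$ is integral, they are then at least $T^{-C}$. Hence the polarization has degree at most $T^C$, and the powers $\lambda^i\in H^1(B_j,\Z)$ with $i<2g$ have Hodge norm at most $T^C$.

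Let $\ell_j\subset\Omega_{B_j}$ be the $\sigma$-eigenline. Theorems \ref{slope} and \ref{colmez} give
\begin{equation}\label{lines}
\adeg\ell_j\le C\,(h(B_j)+\log T)\le C_\varepsilon T^\varepsilon .
\end{equation}

\subsection{The map $f$}
Choose an $E'$-basis of $H^1(A',\Q)$ among the restrictions of our basis of $H^1(A,\Z)$. Consider the composition
\[ H^1(A,\Q)^{\otimes r}\longrightarrow H^1(A',\Q)^{\otimes r}\xrightarrow{\ \det_{E'}\ }E'\longrightarrow E'^{\otimes r}=\bigotimes_{j=1}^rH^1(B_j,\Q). \]
The tensor products are over $\Q$, and the last arrow is the inclusion of the direct factor on which the $r$ actions of $E'$ agree. By (\ref{types}) the $\sigma'$-components of $\bigwedge^r_{E'}H^1(A',\Q)$ and of this factor both have type $(a(\sigma'),r-a(\sigma'))$. So the composition is a morphism of Hodge structures.

We compute its matrix using the powers of $\lambda$ as a basis of $E'$. This involves a bounded number of ring operations and of linear systems of bounded size, starting from integers bounded by $T$. Therefore a nonzero integer multiple $f$ of the composition has an integer matrix with entries at most $T^C$.

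\begin{lemma}\label{f}
The map $f$ is defined over $\Qb$ in de Rham cohomology. It sends the lattice of $\Omega_A^{\otimes r}$ into the lattice of $\bigotimes_j\Omega_{B_j}$, and has norm at most $T^C$ at every complex embedding.
\end{lemma}
\begin{proof}
The restriction $H^1(A,\Z)\to H^1(A',\Z)$ is surjective, so $f$ factors through a morphism $H^1(A',\Z)^{\otimes r}\to\bigotimes_jH^1(B_j,\Z)$. Source and target are K\"unneth summands of $H^r(A'^r,\Z)$ and $H^r(\prod_j B_j,\Z)$, and both varieties have potentially good reduction everywhere. By Theorem \ref{hodge} the morphism is algebraic and integral in de Rham cohomology. It respects the Hodge filtration, whose steps are saturated. Restriction of differentials from $A$ to $A'$ is integral as well. This proves the first two claims.

At the given embedding the Hilbert--Schmidt norm of $f$ is at most $T^C$, by a) and by our bound for the norms of the $\lambda^i$. Its square is the rational number $Tr(f^\dagger f)$, where $f^\dagger$ is the adjoint for the polarizations. This trace can be computed in algebraic de Rham cohomology, and every conjugate of $f$ is again a morphism of Hodge structures (Theorem \ref{hodge}). So the Hilbert--Schmidt norm is the same at all embeddings.
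\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
Let $q=\prod(\alpha-\lambda')$, where $\lambda'$ runs through the distinct eigenvalues of $\alpha$ other than $\lambda$. This operator preserves the lattice of $\Omega_A$ and is a nonzero multiple of the projector onto $H_\sigma$. Since $\alpha$ is normal, $q$ has norm at most $T^C$ at every embedding. The map $f\circ q^{\otimes r}$ on $\Omega_A^{\otimes r}$ therefore induces a nonzero map
\[ \det Q_\sigma\longrightarrow\ell_1\otimes\dots\otimes\ell_r \]
which is integral and has norm at most $T^C$ at every embedding. The product formula gives $\adeg Q_\sigma\le\sum_j\adeg\ell_j+C\log T$, and (\ref{lines}) concludes the proof.
\end{proof}

\section{Construction of our modular forms}

Let $V$ be as in Theorem \ref{general}. We denote by $\Gr$ the variety of pairs $w=(s,\Omega')$, where $s\in V$ and $\Omega'$ is a subspace of $\Omega_s$. Put $Q_w=\Omega_s/\Omega'$, and let $U_w$ be the orthogonal complement of $\Omega'$ in $\Omega_s$. We call $w$ \textbf{admissible} if $s\notin V_0$ and $\rho(\tau,U_w)\ge\dim V$ for a lift $\tau$ of $s$. As $U_w$ depends continuously on $w$, this condition is open in the analytic topology.

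\begin{proposition}\label{ineq}
Every admissible $w=(s,\Omega')\in\Gr(\Qb)$ satisfies
\[ h(A_s)\le C\max(1,\adeg Q_w). \]
\end{proposition}

\subsection{The curvature}
Let $\eta$ be the curvature form of the line bundle $\det Q$ for the Hodge metric.

\begin{lemma}\label{curv}
The form $\eta$ is semipositive. If it vanishes on a holomorphic disc $t\mapsto(\tau(t),\Omega'(t))$, then the orthogonal complement $U(t)\subset H$ of $\Omega'(t)$ in $\Omega_{\tau(t)}$ is independent of $t$.
\end{lemma}
\begin{proof}
The polarization defines a constant hermitian form $(\ ,\ )$ on $H$, for which $H=\Omega'\oplus U\oplus\overline\Omega$ is an orthogonal sum. It is the Hodge metric on $\Omega=\Omega'\oplus U$ and its negative on $\overline\Omega$. Write $\partial=\partial/\partial t$.

Let $G$ be a positive definite holomorphic subbundle of the trivial bundle $H$, and let $\varphi_G$ be the logarithm of the Gram determinant of a holomorphic frame. At a point where the frame $(e_j)$ is orthonormal, differentiation gives
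\[ \partial\bar\partial\varphi_G=\sum_j(p^\perp\partial e_j,p^\perp\partial e_j), \]
where $p^\perp$ is the projection onto $G^\perp$. The metric of $\det Q$ has local weight $\varphi_{\Omega'}-\varphi_\Omega$. With orthonormal bases $(e_j)$ of $\Omega'$ and $(u_j)$ of $U$, extended to sections, we obtain
\[ \partial\bar\partial(\varphi_{\Omega'}-\varphi_\Omega)=\sum_j\|p_U\partial e_j\|^2+\sum_j\|p_{\overline\Omega}\,\partial u_j\|^2\ge0 . \]

Suppose that this vanishes identically. Then $\partial\Omega'\subset\Omega'\oplus\overline\Omega$ and $\partial U\subset\Omega$. We always have $\bar\partial\Omega'\subset\Omega'$ and $\partial\overline\Omega\subset\overline\Omega$. For sections $u$ of $U$ and $v$ of $\overline\Omega$ we get $(u,\bar\partial v)=-(\partial u,v)=0$. So $U^\perp=\Omega'\oplus\overline\Omega$ is stable under $\partial$ and $\bar\partial$, and is therefore constant.
\end{proof}

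\begin{lemma}\label{positive}
Let $W$ be a locally closed complex submanifold of $\Gr(\C)$ of positive dimension, containing an admissible point. Then $\eta|_W$ is positive definite at some point.
\end{lemma}
\begin{proof}
Suppose not. Shrinking $W$, we may assume that all its points are admissible and that $\eta|_W$ has constant rank. Its kernel is then a nonzero complex subbundle of the tangent bundle, which is integrable because $\eta$ is closed. A leaf contains a nonconstant holomorphic disc on which $\eta$ vanishes. Lift it to $(\tau(t),\Omega'(t))$.

By Lemma \ref{curv} the space $U=U(t)$ is constant. Since $\tau(t)$ and $U$ determine $\Omega'(t)$, the map $\tau$ is not constant. Its image lies in $\pi^{-1}(V)$ and in a component of $Y_U$ through $\tau(0)$, which by (\ref{dimY}) has dimension at most $\dim S-\dim V$. Proposition \ref{V0} b) gives $\pi(\tau(0))\in V_0$, a contradiction.
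\end{proof}

\subsection{The forms and their values}
\begin{proof}[Proof of Proposition \ref{ineq}]
By noetherian induction it suffices to take an irreducible $W\subset\Gr$ of positive dimension in which the admissible algebraic points are Zariski dense, and to prove the inequality on a dense open subset of $W$.

We apply Theorem \ref{gabber} to a model of $W$. Then we pass to a subvariety generically finite over $W$, apply Chow's lemma, take the closure in a Grassmann bundle, and resolve the singularities of the generic fibre. After enlarging $K$, this yields:
\begin{itemize}
\item a projective flat integral $\mathcal O_K$-scheme $\mathcal W$, with smooth and geometrically connected generic fibre $\mathcal W_K$, and a semi-abelian scheme $\mathcal G$ over $\mathcal W$;
\item a divisor with normal crossings $\Delta\subset\mathcal W_K$ and an \'etale map $\mathcal W_K\setminus\Delta\to W$, along which $A$ pulls back to $\mathcal G$;
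\item a locally free quotient $\mathcal Q$ of the Hodge bundle $\Omega_{\mathcal G}$ which extends the pull-back of $Q$.
\end{itemize}
Put $L=\det\mathcal Q$ and $\omega=\det\Omega_{\mathcal G}$. By Theorem \ref{gabber} their Hodge metrics have logarithmic singularities along $\Delta$.

We claim that $L$ is big on $\mathcal W_K$. Let $\varphi$ be a local weight of its metric and $z$ a local equation of $\Delta$. By Lemma \ref{curv}, $\varphi$ is plurisubharmonic outside $\Delta$, and $|\varphi|=O(\log(-\log|z|))$ near $\Delta$. So $\varphi+\varepsilon\log|z|$ extends plurisubharmonically for every $\varepsilon>0$. The maximum principle on a polydisc bounds these functions from above independently of $\varepsilon$. Hence $\varphi$ extends too, and $c_1(L)$ contains a closed positive current which equals $\eta$ outside $\Delta$. Boucksom's theorem \cite[Thm.~1.2]{Bou} says that the volume of $L$ is at least the integral of the top power of the absolutely continuous part of such a current. This integral is positive by Lemma \ref{positive}, which proves the claim.

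By Kodaira's lemma there are $m\ge1$ and a nonzero section $F$ of $L^m\otimes\omega^{-1}$ on $\mathcal W_K$ that vanishes along $\Delta$. This is our modular form. After multiplication by an integer it extends over $\mathcal W$. Vanishing along $\Delta$ outweighs the logarithmic singularities, so the Hodge norm of $F$ is bounded at every complex embedding of $K$.

Let $w=(s,\Omega')$ be the image of an algebraic point of $\mathcal W_K\setminus\Delta$ at which $F\neq0$; all algebraic points of a dense open subset of $W$ arise in this way. The point extends to an integral point of $\mathcal W$. Along it $\mathcal G$ becomes the semi-abelian model of $A_s$, and $\mathcal Q$ becomes the lattice of $Q_w$. The value of $F$ is thus a nonzero integral element of $(\det Q_w)^m\otimes(\det\Omega_s)^{-1}$ of bounded norm. By the product formula,
\[ m\,\adeg Q_w-\adeg\Omega_s\ge-C. \qedhere \]
\end{proof}

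\section{Proof of Theorems \ref{main} and \ref{siegel}}

We first prove Theorem \ref{general}. Let $\mathfrak F\subset X$ be the fundamental set of Theorem \ref{definable}, and assume that $V_0$ is defined over $K$.

\subsection{Property (i)}
Let $s\in S(\Qb)$, let $\tau\in\mathfrak F$ be a lift of $s$, and use the standard basis of $H^1(A_\tau,\Z)=\Z^{2g}$. We claim that $(A_s,\mathcal Z_s)$ has size at most
\begin{equation}\label{size}
T=(2\,d(s)\,h(A_s))^C .
\end{equation}
Condition a) holds by Theorem \ref{MW} 2). Together with Theorem \ref{MW} 1) it shows that $\End(A_s)$ has a basis of integer matrices obeying a bound of the form (\ref{size}). The matrices of $\mathcal D$ do not depend on $s$. The commutant of $\mathcal D$, and then its centre, are obtained by solving linear systems of bounded size. So $\mathcal Z_s$ is spanned by integer matrices obeying such a bound. A suitable combination $\alpha_s$ of them, with integer coefficients bounded in terms of $g$, separates the characters of $\mathcal Z_s$. This gives b).

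Now assume $s\in V\setminus V_0$ and $\rho(s)\ge\dim V$. Let $\Omega'$ be the sum of the eigenspaces of $\mathcal Z_s$ in $\Omega_s$ that do not lie in $U_s$. Then $w=(s,\Omega')$ is algebraic, and it is admissible because $U_w=U_s$. At every complex embedding $Q_w$ is the orthogonal sum of the quotients $Q_\sigma$ with $H_\sigma\subset U_s$, and its lattice is contained in the direct sum of their lattices. Propositions \ref{ineq} and \ref{small} give
\[ h(A_s)\le C\max\Big(1,\sum_\sigma\adeg Q_\sigma\Big)\le C_\varepsilon\,(d(s)\,h(A_s))^\varepsilon \]
for all $\varepsilon>0$. This implies (i).

\subsection{Property (ii)}
Let $\mathcal X$ be the set of pairs $(\alpha,\tau)\in M_{2g}(\R)\times(\mathfrak F\cap\pi^{-1}(V))$ for which some sum $U$ of generalized eigenspaces of $\alpha$ in $H$ satisfies
\[ U\subset\Omega_\tau\quad\text{and}\quad\rho(\tau,U)>\dim V. \]
This set is definable in $\R_{an,exp}$.

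Let $s\in V(\Qb)\setminus V_0$ satisfy $\rho(s)>\dim V$. Its $d(s)$ conjugates $s'$ over $K$ have the same properties. Each gives a point $(\alpha_{s'},\tau_{s'})\in\mathcal X$, and the $\tau_{s'}$ are distinct. By (\ref{size}) and (i), the $\alpha_{s'}$ are integer matrices with entries at most $(2d(s))^C$.

Suppose that $d(s)$ is large. Theorem \ref{count} then provides a continuous path $(\alpha(t),\tau(t))$ in $\mathcal X$ with $\alpha$ semialgebraic, $\tau$ nonconstant and $\tau(0)=\tau_{s'}$ for some conjugate $s'$. The sums of generalized eigenspaces of the matrices $\alpha(t)$ form a semialgebraic set of real dimension at most $1$ in the union of the Grassmannians of $H$. Its complex Zariski closure $\mathcal U$ has dimension at most $1$. Consider
\[ I=\{(\tau,U)\in\check X\times\mathcal U\mid U\subset\Omega_\tau,\ \rho(\tau,U)>\dim V\}. \]
By (\ref{dimY}) the fibres of $I\to\mathcal U$ have dimension at most $\dim S-\dim V-1$. So the Zariski closure $Y$ of the image of $I$ in $\check X$ has dimension at most $\dim S-\dim V$. The path $\tau(t)$ lies in $Y\cap\pi^{-1}(V)$, so $\tau(0)$ is not an isolated point of this set. Proposition \ref{V0} b) gives $s'\in V_0$, a contradiction.

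Hence $d(s)$ is bounded, and by (i) so is $h(A_s)$. Faltings' finiteness theorem \cite{Fal} for principally polarized abelian varieties of bounded degree and height now proves (ii). \qed

\subsection{Complex coefficients}
The next lemma removes the restriction to $\Qb$. Its second half uses a standard argument with transcendence degrees, compare \cite{BD}.

\begin{lemma}\label{complex}
Let $S$ be as in \ref{setting} and let $V\subset S$ be Hodge generic over $\C$. Let $\Sigma$ be a set of points of $V$, each of which lies on a special subvariety of codimension greater than $\dim V$. Assume that $\rho(s)>\dim V$ for all algebraic $s\in\Sigma$. Then $\Sigma$ is not Zariski dense in $V$.
\end{lemma}
\begin{proof}
If $V$ is a point, then $\Sigma$ is empty. So let $\dim V>0$. For $s\in\Sigma$ let $N_s$ be the smallest $\Qb$-subvariety containing $s$. Special subvarieties are defined over $\Qb$, so
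\begin{equation}\label{Ns}
\dim\langle N_s\rangle<\dim S-\dim V.
\end{equation}
Suppose first that $V$ is defined over $\Qb$. If $s$ is not algebraic, then $N_s\subset V$ has positive dimension and lies in $V_0$ by Proposition \ref{V0} a). The algebraic points of $\Sigma\setminus V_0$ are finite in number by Theorem \ref{general}.

Otherwise the $\Qb$-Zariski closure $V'$ of $V$ is Hodge generic of dimension $\dim V+b$ with $b\ge1$. Write $V$ as the fibre of an irreducible $\Qb$-family $\mathcal V\subset\Theta\times S$ over a $\Qb$-generic point $\theta\in\Theta(\C)$. Outside a proper $\Qb$-closed subset $V''\subset V'$, the fibres of $\mathcal V\to V'$ have dimension $\dim\Theta-b$. For $s\in\Sigma\setminus V''$ we get
\[ \dim\Theta\le\operatorname{trdeg}\Qb(\theta,s)\le\dim N_s+\dim\Theta-b, \]
that is, $\dim N_s\ge b$. By (\ref{Ns}) we have $\delta(N_s)<\dim S-\dim V'$, so $N_s\subset V'_0$ by Proposition \ref{V0} a). Thus $\Sigma\subset V''\cup V_0'$, and this proper $\Qb$-closed subset of $V'$ does not contain $V$.
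\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{siegel}]
We may add a level structure. A point with a CM subvariety $B$ of dimension $k$ lies on the special subvariety along which $B$ is constant, and this has codimension $c(k)$. Now apply Lemmas \ref{lemsiegel} and \ref{complex}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first show that the irreducible $N\subset V$ with $\delta(N)<\delta(V)$ are all contained in one proper closed subset of $V$. The variety $\langle V\rangle$ is the image of a ball quotient under a finite morphism of Shimura varieties. Such morphisms preserve $\delta$, so we may assume that $V$ is Hodge generic. If $\dim S\le1$ there is no such $N$. Otherwise we may assume that $S$ is as in \ref{ball}. The $N$ of positive dimension lie in $V_0$ by Proposition \ref{V0} a). The remaining ones are the points $s$ with $\operatorname{codim}\langle s\rangle>\dim V$, and these are not Zariski dense by Lemmas \ref{lemball} and \ref{complex}.

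This already gives the second assertion. Every optimal $N\neq V$ satisfies $\delta(N)<\delta(V)$. So it lies in one of finitely many proper irreducible subvarieties of $V$, and it is optimal there as well. Induction on $\dim V$ finishes the proof.
\end{proof}

\begin{remark}
We end by comparing our result with those of Daw and Orr \cite{DO21,DO23}. Their method needs a curve and a degeneration, but it also reaches special subvarieties such as the quaternionic curves in $\mathcal A_2$. Ours needs neither, but it says nothing about the general points of those curves, where $U_s=0$. Ball quotients are distinguished by Lemma \ref{lemball}: there the definite part accounts for the full codimension of every special subvariety. We do not claim that our bounds are effective.
\end{remark}

\appendix

\section{Abelian varieties}
In this appendix constants depend only on the dimension $g$.

\begin{theorem}\label{MW}
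Let $A$ be principally polarized and defined over a number field of degree $d$.

1) (\cite{MW}, see also \cite{GR}) The discriminant of $\End(A_{\Qb})$ for the Rosati form is at most $(2d\,h(A))^C$. As this form is integral, the ring has a basis whose elements have Hodge operator norm at most $(2d\,h(A))^C$.

2) (Matrix lemma, \cite{Mas,Aut}) If $\tau$ is a period matrix of $A$ in Siegel's fundamental domain, then $\|\operatorname{Im}\tau\|\le Cd\,h(A)$. Hence the Gram matrix of the Hodge metric in the associated basis, and its inverse, have entries at most $Cd\,h(A)$.
\end{theorem}

\begin{theorem}[Bost, see \cite{Gau}]\label{slope}
If $B$ is an abelian variety over $\Qb$ with a polarization of degree $m$, then every line $\ell\subset\Omega_B$ defined over $\Qb$ satisfies $\adeg\ell\le C(h(B)+\log m)$.
\end{theorem}

\begin{theorem}[{\cite[Cor.~3.3]{Tsi}}, from \cite{AGHM,YZ}]\label{colmez}
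If $B$ has Complex Multiplication by the ring of integers of a CM field $E$ of degree $2g$, then $h(B)\le C_\varepsilon|\operatorname{disc}E|^\varepsilon$.
\end{theorem}
The reference treats primitive types. For other types $B$ is a product of simple varieties with Complex Multiplication by the ring of integers of a subfield, so the bound follows.

\begin{theorem}\label{hodge}
Let $A_1,A_2$ be abelian varieties over $\Qb$ and let $f:H^r(A_1,\Z)\to H^r(A_2,\Z)$ be a morphism of Hodge structures. Then $f$ is defined over $\Qb$ in de Rham cohomology, and its Galois conjugates are morphisms of Hodge structures. If $A_1$ and $A_2$ have potentially good reduction everywhere, then $f$ respects the de Rham cohomology lattices of their abelian schemes.
\end{theorem}
\begin{proof}
The first statement is Deligne's theorem on absolute Hodge classes \cite{Del82}. It also shows that the maps $f\otimes\Z_p$ on \'etale cohomology are Galois equivariant over a suitable number field. At each place above $p$ they correspond to $f$ under the de Rham comparison isomorphism, by the theorem of Blasius and Wintenberger \cite{Bla}. Finally, there is a functor from Galois stable lattices $\Lambda$ in de Rham representations to lattices in $D_{dR}(\Lambda[1/p])$. It sends the \'etale cohomology of a smooth proper scheme with torsion free de Rham cohomology, such as an abelian scheme, to its integral de Rham cohomology (\cite[Thm.~8.7]{CK}, building on \cite{BMS}). Apply this functor to $f\otimes\Z_p$.
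\end{proof}

\begin{theorem}\label{gabber}
1) (Gabber's lemma, \cite[1.6]{Del85}) Let $A$ be an abelian scheme over a separated $\mathcal O_K$-scheme $Y$ of finite type. There are a proper surjection $Y'\to Y$ and an open immersion of $Y'$ into a proper $\mathcal O_K$-scheme, over which the pull-back of $A$ extends to a semi-abelian scheme.

2) (\cite{Mum,FC}) Let a semi-abelian scheme over a smooth complex variety be abelian and principally polarized outside a divisor with normal crossings, with local equation $z$. Near the divisor, the ratio of the Hodge metric to a smooth metric on its Hodge bundle is bounded above and below by powers of $-\log|z|$.
\end{theorem}

\section{Shimura varieties}
Let $\pi:X\to S$ be as in \ref{setting}. For irreducible $N\subset S$ let $\langle N\rangle_{ws}$ be the smallest weakly special subvariety containing $N$, and put $\delta_{ws}(N)=\dim\langle N\rangle_{ws}-\dim N\le\delta(N)$. Weakly optimal subvarieties are defined like optimal ones, with $\delta_{ws}$ in place of $\delta$.

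\begin{theorem}\label{AS}
1) (Ax--Schanuel, \cite{MPT}, applied inside $\langle N\rangle_{ws}$) Let $V\subset S$ and $Y\subset\check X$ be algebraic, let $R$ be an irreducible analytic component of $Y\cap\pi^{-1}(V)$, and let $N$ be the Zariski closure of $\pi(R)$. Then $\delta_{ws}(N)\le\dim Y-\dim R$.

2) (\cite[Prop.~6.3]{DR}, together with 1)) Given $V\subset S$, there are finitely many connected Shimura subdata $X'\subset X$, each with a splitting $X'=X_1\times X_2$ coming from a factorization of its adjoint group over $\Q$, with the following property. For every weakly optimal $N\subset V$ the variety $\langle N\rangle_{ws}$ is the image of some $X_1\times\{x_2\}$.
\end{theorem}

The following consequence is well known, compare \cite{DR,BKU}.

\begin{proposition}\label{V0}
Let $V\subset S$ be Hodge generic. There is a finite union of proper special subvarieties whose intersection $V_0$ with $V$ contains
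\begin{itemize}
\item[a)] every irreducible $N\subset V$ with $\dim N>0$ and $\delta_{ws}(N)<\dim S-\dim V$, and
\item[b)] the image of every non-isolated point of $Y\cap\pi^{-1}(V)$, whenever $Y\subset\check X$ is algebraic of dimension at most $\dim S-\dim V$.
\end{itemize}
\end{proposition}
\begin{proof}
Take the images of those $X'$ in Theorem \ref{AS} 2) which differ from $X$. For $N$ as in a), choose a maximal irreducible $N'$ with $N\subset N'\subset V$ and $\delta_{ws}(N')\le\delta_{ws}(N)$. It is weakly optimal. The variety $\langle N'\rangle_{ws}$ has positive dimension, and it differs from $S$ because $\delta_{ws}(N')<\dim S-\dim V$. As the adjoint group of $S$ is $\Q$-simple, the corresponding $X'$ is not $X$. This proves a), and b) follows from a) and Theorem \ref{AS} 1).
\end{proof}

\begin{theorem}[\cite{KUY,Orr}]\label{definable}
There is a semialgebraic set $\mathfrak F\subset X$ with $\pi(\mathfrak F)=S$, contained in finitely many $Sp_{2g}(\Z)$-translates of Siegel's fundamental domain, such that $\pi|_{\mathfrak F}$ is definable in $\R_{an,exp}$.
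\end{theorem}

\begin{theorem}[{\cite[Cor.~7.2]{HP16}}]\label{count}
Let $\mathcal X\subset\R^a\times\R^b$ be definable in $\R_{an,exp}$ and let $\varepsilon>0$. There is a constant $c$ with the following property. Let $\Sigma\subset\mathcal X$ be a set of points whose first components are integer vectors with entries at most $T$ in absolute value, where $T\geq1$, and whose second components take more than $cT^\varepsilon$ values. Then there is a continuous path $[0,1]\to\mathcal X$ whose first component is semialgebraic, and whose second component is nonconstant and starts at one of these values.
\end{theorem}

\begin{thebibliography}{AGHM18}
\bibitem[AGHM18]{AGHM} F. Andreatta, E. Goren, B. Howard, K. Madapusi Pera. Faltings heights of abelian varieties with complex multiplication. \emph{Ann. of Math.} 187, 2018.
\bibitem[Aut13]{Aut} P. Autissier. Un lemme matriciel effectif pour les vari\'et\'es ab\'eliennes principalement polaris\'ees. \emph{Rev. Mat. Iberoam.} 29, 2013.
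\bibitem[BD]{BD} F. Barroero, G. Dill. Distinguished categories and the Zilber--Pink conjecture. arXiv preprint, 2021.
\bibitem[BKU24]{BKU} G. Baldi, B. Klingler, E. Ullmo. On the distribution of the Hodge locus. \emph{Invent. Math.} 235, 2024.
\bibitem[Bla94]{Bla} D. Blasius. A $p$-adic property of Hodge classes on abelian varieties. In \emph{Motives}, Proc. Sympos. Pure Math. 55, 1994.
\bibitem[BMS18]{BMS} B. Bhatt, M. Morrow, P. Scholze. Integral $p$-adic Hodge theory. \emph{Publ. Math. IH\'ES} 128, 2018.
\bibitem[Bou02]{Bou} S. Boucksom. On the volume of a line bundle. \emph{Internat. J. Math.} 13, 2002.
\bibitem[CK19]{CK} K. \v Cesnavi\v cius, T. Koshikawa. The $A_{\rm inf}$-cohomology in the semistable case. \emph{Compos. Math.} 155, 2019.
\bibitem[Del82]{Del82} P. Deligne. Hodge cycles on abelian varieties. In Lecture Notes in Math. 900, 1982.
\bibitem[Del85]{Del85} P. Deligne. Preuve des conjectures de Tate et de Shafarevitch. S\'eminaire Bourbaki 616, \emph{Ast\'erisque} 121--122, 1985.
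\bibitem[DGH21]{DGH} V. Dimitrov, Z. Gao, P. Habegger. Uniformity in Mordell--Lang for curves. \emph{Ann. of Math.} 194, 2021.
\bibitem[DO21]{DO21} C. Daw, M. Orr. Unlikely intersections with $E\times CM$ curves in $\mathcal A_2$. \emph{Ann. Sc. Norm. Super. Pisa} 22, 2021.
\bibitem[DO23]{DO23} C. Daw, M. Orr. The large Galois orbits conjecture under multiplicative degeneration. arXiv preprint, 2023.
\bibitem[DR18]{DR} C. Daw, J. Ren. Applications of the hyperbolic Ax--Schanuel conjecture. \emph{Compos. Math.} 154, 2018.
\bibitem[Fal83]{Fal} G. Faltings. Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern. \emph{Invent. Math.} 73, 1983.
\bibitem[FC90]{FC} G. Faltings, C.-L. Chai. \emph{Degeneration of abelian varieties}. Springer, 1990.
\bibitem[Fuj78]{Fuj} T. Fujita. The sheaf of relative canonical forms of a K\"ahler fiber space over a curve. \emph{Proc. Japan Acad.} 54, 1978.
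\bibitem[Gau06]{Gau} \'E. Gaudron. Formes lin\'eaires de logarithmes effectives sur les vari\'et\'es ab\'eliennes. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 39, 2006.
\bibitem[GR14]{GR} \'E. Gaudron, G. R\'emond. Polarisations et isog\'enies. \emph{Duke Math. J.} 163, 2014.
\bibitem[Hab09]{Hab} P. Habegger. On the bounded height conjecture. \emph{Int. Math. Res. Not.}, 2009.
\bibitem[HP12]{HP12} P. Habegger, J. Pila. Some unlikely intersections beyond Andr\'e--Oort. \emph{Compos. Math.} 148, 2012.
\bibitem[HP16]{HP16} P. Habegger, J. Pila. O-minimality and certain atypical intersections. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49, 2016.
\bibitem[KUY16]{KUY} B. Klingler, E. Ullmo, A. Yafaev. The hyperbolic Ax--Lindemann--Weierstrass conjecture. \emph{Publ. Math. IH\'ES} 123, 2016.
\bibitem[Mas87]{Mas} D. Masser. Small values of heights on families of abelian varieties. In Lecture Notes in Math. 1290, 1987.
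\bibitem[MPT19]{MPT} N. Mok, J. Pila, J. Tsimerman. Ax--Schanuel for Shimura varieties. \emph{Ann. of Math.} 189, 2019.
\bibitem[Mum77]{Mum} D. Mumford. Hirzebruch's proportionality theorem in the non-compact case. \emph{Invent. Math.} 42, 1977.
\bibitem[MW94]{MW} D. Masser, G. W\"ustholz. Endomorphism estimates for abelian varieties. \emph{Math. Z.} 215, 1994.
\bibitem[Orr18]{Orr} M. Orr. Height bounds and the Siegel property. \emph{Algebra Number Theory} 12, 2018. Correction with C. Schnell, ibid. 17, 2023.
\bibitem[Pin05]{Pink} R. Pink. A common generalization of the conjectures of Andr\'e--Oort, Manin--Mumford, and Mordell--Lang. Preprint, 2005.
\bibitem[PR94]{PR} V. Platonov, A. Rapinchuk. \emph{Algebraic groups and number theory}. Academic Press, 1994.
\bibitem[PST21]{PST} J. Pila, A. Shankar, J. Tsimerman. Canonical heights on Shimura varieties and the Andr\'e--Oort conjecture. With an appendix by H. Esnault and M. Groechenig. arXiv:2109.08788.
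\bibitem[Tsi18]{Tsi} J. Tsimerman. The Andr\'e--Oort conjecture for $\mathcal A_g$. \emph{Ann. of Math.} 187, 2018.
\bibitem[Yal10]{Yal} B. Yalkinoglu. On Bost-Connes type systems and Complex Multiplication. arXiv preprint, 2010.
\bibitem[YZ18]{YZ} X. Yuan, S.-W. Zhang. On the averaged Colmez conjecture. \emph{Ann. of Math.} 187, 2018.
\bibitem[Zil02]{Zil} B. Zilber. Exponential sums equations and the Schanuel conjecture. \emph{J. London Math. Soc.} 65, 2002.
\end{thebibliography}

\end{document}
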